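\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb,amsthm,booktabs,tabularx,paralist}
\usepackage[linesnumbered,boxruled]{algorithm2e}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\problemdef}[3]{\begin{center}\begin{minipage}{0.95\textwidth}
\textsc{#1}\par\vspace{2pt}
\begin{tabularx}{\textwidth}{@{}lX@{}}\textbf{Input:}&#2\\ \textbf{Output:}&#3\end{tabularx}
\end{minipage}\end{center}}
\newcommand{\TG}{\boldsymbol{G}}
\newcommand{\TE}{\boldsymbol{E}}
\newcommand{\ON}{\mathcal{O}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\ramp}{ramp}
\DeclareMathOperator{\capp}{cap}
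\DeclareMathOperator{\Ball}{Ball}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\mv}{mv}

\title{Temporal Separators:\\ Beating Every Polynomial Factor in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how well one can approximate the cheapest vertex set whose deletion destroys all time-respecting paths from~$s$ to~$z$ in a temporal graph. This problem is NP-hard even on very restricted classes of temporal graphs, and the known approximation ratios are linear in the number of time steps. For every fixed $\eps>0$, we give a deterministic polynomial-time $\ON(|\TE|^\eps)$-approximation, where $|\TE|$ is the number of time-edges. The algorithm works on all temporal graphs, for strict and non-strict paths, and for vertex and edge deletion with arbitrary costs. It rounds a linear program by conditioning in logarithmically many adaptive rounds. We show that a suitable fractional solution can be found in polynomial time despite this adaptivity.

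\medskip\noindent\emph{Keywords:} Temporal Paths, Approximation Algorithms, Length-Bounded Cuts, Sherali--Adams Hierarchy, Convex Programming
\end{abstract}

\section{Introduction}

How many stations must be closed until no train connection leads from one city to another? The answer depends on the timetable as much as on the tracks. Such questions are modeled by a \emph{temporal graph} $\TG=(V,\TE,\tau)$, which has a vertex set~$V$ and a set $\TE\subseteq\binom V2\times\{1,\dots,\tau\}$ of \emph{time-edges}. A \emph{temporal $(s,z)$-path} is a path of time-edges from $s$ to $z$ whose labels do not decrease. It is \emph{strict} if the labels increase. A set $S\subseteq V\setminus\{s,z\}$ that meets all temporal $(s,z)$-paths is a \emph{temporal $(s,z)$-separator}.

\problemdef{Minimum Temporal $(s,z)$-Separation}
{A temporal graph $\TG=(V,\TE,\tau)$, distinct vertices $s,z\in V$, and non-negative integer vertex costs.}
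{A temporal $(s,z)$-separator of minimum cost.}

Kempe, Kleinberg, and Kumar~\cite{KKK} proved that this problem is NP-hard and that Menger's theorem fails for it. Fluschnik, Molter, Niedermeier, Renken, and Zschoche~\cite{FMNRZ} searched for classes of temporal graphs on which it becomes tractable, and found that hardness survives most natural restrictions of the layers, of the underlying graph, and of the evolution over time. This suggests leaving the input unrestricted and asking for approximate solutions. Here little is known. The guarantees we are aware of are linear in~$\tau$~\cite{HKP,DL}, so for unit costs and $\tau\ge|V|$ they are no better than deleting all vertices.

\paragraph{Our contributions.}
We show that every polynomial factor can be beaten.

\begin{theorem}\label{thm:main}
For every fixed $\eps>0$, \textsc{Minimum Temporal $(s,z)$-Separation} has a deterministic polynomial-time $\ON(|\TE|^\eps)$-approximation. The same holds for strict paths, and for deleting edges of the underlying graph instead of vertices.
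\end{theorem}

If each edge has polynomially many labels, then Theorem~\ref{thm:main} gives the ratio $\ON(|V|^\eps)$ for every $\eps>0$. In particular, this holds in the model of Kempe et al., where each edge has one label. We prove the theorem for a more general cut problem, which also contains \textsc{Length-Bounded Cut} and \textsc{Chain SAT} with chains of unbounded length. The proof has two parts.
\begin{compactitem}
\item We give a recursive rounding procedure for a Sherali--Adams-type linear program. A fractional solution defines a metric on the events ``vertex $v$ is reached by time~$t$''. If the balls of this metric contain few events, then we recurse into the balls. If they contain many, then conditioning on constantly many events breaks them up. We pay a constant factor per round, and the subproblems shrink by a much larger constant factor.
\item What the procedure conditions on depends on the fractional solution, and there are logarithmically many rounds. Preparing for all choices takes superpolynomial time. We generate only the choices that are needed. The choices are made robust against small changes of the solution, and a convex quadratic objective ensures that each round is revised only constantly often per revision of the previous round.
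\end{compactitem}

\paragraph{Related work.}
Zschoche et al.~\cite{ZFMN} showed NP-hardness already for $\tau=2$. Deleting individual time-edges is polynomial-time solvable~\cite{Berman}. Harutyunyan et al.~\cite{HKP} gave a $\tau$-approximation and introduced a variant with deadlines, which we do not consider. For that variant, Dondi and Lafond~\cite{DL} proved strong inapproximability and, in the strict case, a ratio linear in the deadline. For \textsc{Length-Bounded Cut} in $n$-vertex graphs, Baier et al.~\cite{Baier} obtained the ratios $\ON(\sqrt n)$ for vertex deletion and $\ON(n^{2/3})$ for edge deletion, and showed flow-cut gaps of the same order. Thus the standard path relaxation cannot yield Theorem~\ref{thm:main}. Lee~\cite{Lee} ruled out constant ratios for \textsc{Length-Bounded Cut} under the Unique Games Conjecture. Cut problems with bundles of arcs, including \textsc{Chain SAT}, have been studied in parameterized complexity~\cite{CEM,KKPW}.

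We build on several known ideas: the hierarchy of Sherali and Adams~\cite{SA}, choosing a radius at which a ball grows slowly~\cite{AP,LR}, and removing global correlation by conditioning~\cite{BRS,RT}. Guruswami and Sinop~\cite{GS} showed how to compute only the part of a hierarchy solution that a rounding algorithm reads. In their solver the number of adaptive rounds appears in the exponent of the running time, which is too slow for our purpose. Our way around this is an energy-increment argument in the spirit of regularity lemmas~\cite{FK}.

\paragraph{Organization.}
Section~\ref{sec:prelim} introduces the general cut problem and its relaxation. Section~\ref{sec:tasks} defines the subproblems of the recursion and the notion of a settled fractional solution. In Section~\ref{sec:round} we round settled solutions, and in Section~\ref{sec:search} we compute them. We conclude in Section~\ref{sec:concl}.

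\section{Preliminaries}\label{sec:prelim}

We fix $\eps\in(0,1]$. All constants, including those hidden in $\ON(\cdot)$, may depend on~$\eps$. We write $x^+:=\max\{x,0\}$. For $a<b$, the function $\ramp_{a,b}$ is $1$ on $(-\infty,a]$, is $0$ on $[b,\infty]$, and is linear in between. For a function $u$ on a finite set, $\norm u$ is its $\ell_1$-norm and $u(S):=\sum_{A\in S}u(A)$. We let $\capp_\kappa(u):=u\cdot\min\{1,\kappa/\norm u\}$, with $\capp_\kappa(0):=0$. This is the radial projection onto a norm ball, and hence it is $2$-Lipschitz.

\paragraph{Chained cuts.}
We work with the following problem.

\problemdef{Chained Cut}
{A simple directed graph with $N$ nodes and terminals $s\ne z$. Each arc is \emph{hard} or \emph{soft}. The soft arcs are partitioned into \emph{bundles} $v$ with non-negative integer costs $c(v)$. For each bundle, the endpoints of its arcs are covered by at most four directed paths of hard arcs.}
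{A minimum-cost \emph{cut}, that is, a set of bundles such that every $(s,z)$-path uses an arc of one of them.}

We assume that some cut exists, which is easy to check.

\begin{theorem}\label{thm:cc}
\textsc{Chained Cut} has a deterministic polynomial-time $\ON(N^\eps)$-approximation.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:cc}]
We use a static expansion. For each $v\in V\setminus\{s,z\}$ and each label $t$ of a time-edge at $v$, create nodes $v_t^-,v_t^+$ and a soft arc $(v_t^-,v_t^+)$. These arcs form the bundle of $v$. Join the nodes $v_t^-$ by a hard path in order of increasing $t$, and likewise the nodes $v_t^+$. For each time-edge $(\{v,w\},t)$ and both of its directions, add a hard arc $(v_t^+,w^-_{t'})$. Here $t'=t$ for non-strict paths. For strict paths, $t'$ is the next label at $w$ after $t$, and the arc is omitted if there is none. Time-edges at $s$ give arcs out of the node $s$ only, and time-edges at $z$ give arcs into the node $z$ only. The $(s,z)$-paths avoiding the bundles of a vertex set $S$ correspond to the temporal $(s,z)$-walks in $\TG-S$, and each such walk contains a temporal path. Thus cuts and separators coincide.

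For edge deletion, make all arcs $(v_t^-,v_t^+)$ hard, and subdivide the arcs that represent time-edges twice. The middle arcs belonging to one underlying edge form a bundle. For each of the two directions of the edge, join the tails of these arcs by a hard path in order of time, and likewise their heads. These four paths only allow waiting before the edge is traversed, so again the solutions coincide. In all cases $N\le8|\TE|+2$.
\end{proof}

Destroying all $(s,z)$-paths with at most $\ell$ edges in a static graph is the strict case with $\ell$ identical layers. In \textsc{Chain SAT}, each bundle is itself a directed path. Subdividing its arcs twice and joining the tails and the heads of the middle arcs in path order gives an equivalent instance of \textsc{Chained Cut}. The rest of the paper proves Theorem~\ref{thm:cc}.

\paragraph{Local measures.}
We regard each node $A$ and each bundle $v$ as a Boolean variable, meaning ``$A$ is reachable from $s$'' and ``$v$ is deleted''. Let $r$ be a constant, fixed in Section~\ref{sec:tasks}, and let $q:=r+3$. A \emph{term} is a set of at most $q$ literals. It is \emph{forbidden} if it contains a variable and its negation, or $\{A,\neg B\}$ for a hard arc $(A,B)$, or $\{A,\neg B,\neg v\}$ for an arc $(A,B)$ of bundle~$v$. A \emph{local measure} is a non-negative function $y$ on terms that vanishes on forbidden terms and satisfies
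\[
y(\gamma)=y(\gamma\cup\{X\})+y(\gamma\cup\{\neg X\})\qquad\text{for all variables $X$ and all $|\gamma|<q$.}
\]
On any $q$ variables, $y$ is an ordinary measure of total \emph{mass} $|y|:=y(\emptyset)$. We do not normalize the mass. We write
\begin{gather*}
p(A):=y(A),\qquad \bar p(A):=y(\neg A),\qquad \err(A):=\min\{p(A),\bar p(A)\},\\
x(v):=y(v),\qquad d(A,B):=y(A,\neg B)+y(\neg A,B).
\end{gather*}
The following facts involve at most three variables at a time. The function $d$ is a pseudometric, and $p$, $\bar p$, and $\err$ are $1$-Lipschitz with respect to it. A hard arc $(A,B)$ has $d(A,B)=p(B)-p(A)$, and hence so has a hard path from $A$ to $B$. An arc $(A,B)$ of bundle $v$ has $p(A)-p(B)\le x(v)$. We let $\Ball(A,\rho):=\{B\mid d(A,B)\le\rho\}$.

\paragraph{Pivots and filters.}
A \emph{pivot} $\alpha$ is a probability distribution on the nodes. We condition on the truth value of a node drawn from $\alpha$ by setting
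\[
y^{\alpha}(\gamma):=\sum_C\alpha(C)\,y(\gamma\cup\{C\}),\qquad
y^{\neg\alpha}(\gamma):=\sum_C\alpha(C)\,y(\gamma\cup\{\neg C\}).
\]
Thus $y^\alpha+y^{\neg\alpha}=y$. A \emph{filter} $\sigma$ is a sequence of at most $r$ pivots or negated pivots, and $y^\sigma$ results from applying them in turn. The function $y^\sigma\le y$ is defined at least on terms with three literals, so the facts above hold for it. We use the notation $p^\sigma$, $d^\sigma$, and so on. For $d(A,\alpha):=\sum_C\alpha(C)\,d(A,C)$, the triangle inequalities among two nodes and $\alpha$ hold, and
\begin{equation}\label{eq:dist}
d(A,\alpha)=\bar p^{\,\alpha}(A)+p^{\neg\alpha}(A)=2\bar p^{\,\alpha}(A)+p(A)-|y^\alpha|,
\qquad \bigl|p(A)-|y^\alpha|\bigr|\le d(A,\alpha).
\end{equation}

\section{Tasks and Plans}\label{sec:tasks}

A subproblem of our recursion asks to destroy all paths that stay within some node set and along which $p$ drops by at least $\theta$. We call it a task. The node set will be a function with values in $[0,1]$, so that it depends continuously on the fractional solution.

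\paragraph{Constants.}
The following rational constants are chosen in the order listed. Let $M:=128$, let $L$ be an integer with $L^\eps\ge2M^2$, let $C_0:=8LM^4$, and let $i_1$ be an integer with $2^{i_1}\ge176\,C_0$. Put
\[
\Lambda_1:=44,\qquad\Lambda_2:=45M^{i_1+1},\qquad\Lambda_3:=40\Lambda_2,\qquad C_1:=600\,C_0^2\Lambda_3 .
\]
Choose $\varphi_1\in(0,\frac12]$ with $15\,C_1\varphi_1^\eps\le1$, a power of two $K\ge6000\Lambda_2^2/\varphi_1$, and $\varphi_2\in(0,\varphi_1]$ with $600KC_1\varphi_2^\eps\le1$. Finally, let $\xi:=\varphi_2^2/(4000K\Lambda_2)$ and $r:=\lceil4/\xi^2\rceil$.

\begin{definition}
A \emph{task} has a \emph{kind} in $\{1,2,3\}$, a \emph{sign} in $\{+,-\}$, a \emph{threshold} $\theta$, a \emph{mass bound} $m$, a \emph{size} $t$, and a \emph{capacity} $\kappa$. We write $t_i:=tL^{-i}$ and $\rho_i:=\theta M^{-i-2}$. The \emph{scales} of a task of kind 1 or 3 are the integers $i\ge0$ with $t_i\ge1$. A task of kind 2 has the single scale~$0$. A function $u$ from the nodes to $[0,1]$ is \emph{admissible} if $\norm u\le\kappa$.
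\end{definition}

The \emph{root} task has kind 3, sign $+$, $\theta=m=1$, and $t=\kappa=N$. All other tasks are created by \emph{plans}. A plan belongs to a task and one of its scales. It has a \emph{defect}, which is a function of an admissible $u$ and a local measure $y$ and says how badly the plan fits them. Each \emph{child} created by the plan comes with a filter $\sigma$ and a \emph{test} $\psi$, which assigns to each node a value in $[0,1]$ depending on $y$. Primed symbols refer to the child.

\paragraph{Plans for kinds 1 and 3.}
Let $i$ be a scale and $\rho:=\rho_i$. A plan is a list of at most $2\kappa^2/t_{i+1}^2$ pivots, which should come close to every heavy ball of radius $\rho$. Its defect is $(2\Pi/t_{i+1}^2-1)^+$, where
\[
\Pi:=\sum_{A,B}u(A)u(B)\,\ramp_{2\rho,3\rho}\bigl(d(A,B)\bigr)\Bigl(1-\ramp_{9\rho,10\rho}\bigl(\min_\alpha d(A,\alpha)\bigr)\Bigr)
\]
and the minimum over an empty list is $\infty$. Each pivot $\alpha$ creates one child. The filter is $\alpha$ if the task has sign $+$ and $\neg\alpha$ otherwise, and the child has the opposite sign. Moreover,
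\[
\theta':=\rho,\qquad t':=\kappa':=t_i,\qquad\psi(A):=\ramp_{43\rho,44\rho}\bigl(d(A,\alpha)\bigr).
\]
Let $\Lambda$ be $\Lambda_1$ or $\Lambda_3$ according to the kind of the task. If the task has kind 1 and $i<i_1$, then the child has kind 2 and $m':=\Lambda_2\rho$. Otherwise, it has kind 1 and $m':=(\Lambda+1)\theta$. In both cases $m'\ge(\Lambda+1)\theta$.

\paragraph{Plans for kind 2.}
Here $m=\Lambda_2\theta$ and $\kappa=t\ge1$. A plan is a binary decision tree of depth at most $r$ with a pivot at each inner vertex. We identify its vertices with filters, so that $y=\sum_\sigma y^\sigma$ with $\sigma$ ranging over the leaves. In most leaves, few pairs of undecided nodes should be close to each other. The defect is $\bigl(\Phi/(\xi t^2\max\{m,|y|\})-1\bigr)^+$, where
\[
\Phi:=\sum_{\text{leaves }\sigma}\Phi_\sigma,\qquad
\Phi_\sigma:=\sum_{A,B}u(A)u(B)\bigl(\err^\sigma(A)-8d^\sigma(A,B)\bigr)^+ .
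\]
All children have kind 3 and sign $+$.
\begin{compactitem}
\item For each leaf $\sigma$ and each $\ell\in\{1,\frac12,\dots,2^{-r}\}$ there is a \emph{leaf child} with filter $\sigma$, test $\psi\equiv1$, and $\theta':=\ell\theta/40$, $m':=\ell m$, $t':=\varphi_2t$, $\kappa':=t$.
\item For each map $w$ from the leaves to $\{0,1,2,4,\dots,2^r\}$ there is a \emph{repair child} with the empty filter, $\theta':=\theta/5$, $m':=m$, $t':=\kappa':=\varphi_1t$, and
\[
\psi(A):=1-\ramp_{\theta/20,\theta/10}\Bigl(\Bigl|\sum_\sigma w_\sigma p^\sigma(A)-p(A)\Bigr|\Bigr).
\]
\end{compactitem}
Every task satisfies $m\ge\theta$ and $\varphi_2\le t\le\kappa\le t/\varphi_2$. Tasks of kind 3 satisfy $m\le\Lambda_3\theta$.

\begin{lemma}\label{lem:plan}
Given a task, a scale $i$, an admissible function $a$, and a local measure $y$, one can compute in polynomial time a plan with defect $0$ at $(a,y)$. Each of its pivots satisfies $\alpha\le\ON(L^{2i})\cdot a/\kappa$ pointwise and has a common denominator of $\ON(\log N)$ bits.
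\end{lemma}
\begin{proof}
Let $a_0:=t_{i+1}^2/(2\kappa)$ for kinds 1 and 3, and $a_0:=\xi t/2$ for kind 2. The \emph{pivot of} a node set $\mathcal B$ with $a(\mathcal B)>a_0$ is the distribution on $\mathcal B$ proportional to $\lfloor2Na(C)/a_0\rfloor$. These integers sum to more than $N$, so the pivot is at most $2a/a_0$. We use only such pivots, which gives the second claim.

\emph{Kinds 1 and 3.} While some node $A$ has $\min_\alpha d(A,\alpha)>9\rho$ and $a(\Ball(A,3\rho))>a_0$, add the pivot of this ball. All nodes within distance $6\rho$ of $A$ are then within distance $9\rho$ of the new pivot. Hence the balls are disjoint, and there are at most $\kappa/a_0$ of them. At the end, $\Pi\le\kappa a_0=t_{i+1}^2/2$.

\emph{Kind 2.} Start with a single leaf. While some leaf $\sigma$ of depth less than $r$ has $\Phi_\sigma>\xi t^2|y^\sigma|/2$, split it as follows. Since $\norm a\le t$, there is a node $A$ such that $\mathcal B:=\{B\mid d^\sigma(A,B)<\err^\sigma(A)/8\}$ satisfies
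\[
a(\mathcal B)\err^\sigma(A)>a_0|y^\sigma| .
\]
In particular $a(\mathcal B)>a_0$. Split $\sigma$ by the pivot $\alpha$ of $\mathcal B$.

Consider the potential $\sum_{\text{leaves }\sigma}\sum_Ba(B)\err^\sigma(B)$, which is initially at most $t|y|/2$. A split does not increase the contribution of any node. For $B\in\mathcal B$ we have $\err^\sigma(B)\ge\frac78\err^\sigma(A)$, whereas by~\eqref{eq:dist} the two values that replace it sum to at most $d^\sigma(B,\alpha)\le\frac14\err^\sigma(A)$. So the potential drops by at least $a_0|y^\sigma|/2$. It follows that the masses of all inner vertices sum to at most $t|y|/a_0=2|y|/\xi$. The mass of a leaf of depth $r$ is counted $r$ times in this sum, so these leaves have total mass at most $2|y|/(\xi r)\le\xi|y|/2$. They satisfy $\Phi_\sigma\le t^2|y^\sigma|$, and all other leaves satisfy $\Phi_\sigma\le\xi t^2|y^\sigma|/2$. Hence $\Phi\le\xi t^2|y|$.
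\end{proof}

\paragraph{Task trees.}
A plan made for one fractional solution may not fit the next one. We therefore plan repeatedly. The \emph{task tree} $\T_0$ consists of the root, which has \emph{birth} $b=0$. In \emph{stage} $j$, every task of $\T_j$ receives one new plan for each of its scales. Adding the children of these plans, with birth $j+1$, gives $\T_{j+1}$. A new plan should matter only to the extent that its predecessor fails. So for a task $T$, a scale $i$, and $j\ge b(T)$ we define the \emph{gate}
\[
g_{T,i,j}(u,y):=\begin{cases}1&\text{if }j=b(T),\\
\min\{1,\ \text{defect at $(u,y)$ of the plan for $(T,i)$ from stage $j-1$}\}&\text{otherwise.}\end{cases}
\]

Fix a budget $c^*$. A \emph{solution} for $\T_k$ is a family $y=(y_T)_{T\in\T_k}$ of local measures with the following properties. At the root, $|y|=p(s)=1$, $p(z)=0$, and $\sum_vc(v)x(v)\le c^*$. If $T'$ is a child of $T$ with filter $\sigma$, then $y_{T'}$ and $y_T^\sigma$ agree on all terms with at most three literals. These are linear constraints.

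Every cut of cost at most $c^*$ gives a solution for every task tree. Indeed, take the truth assignment defined by the cut, and let each $y_T$ be a multiple of the point measure on this assignment. The multiple is $1$ at the root and is determined by the filters elsewhere.

A solution $y$ defines an admissible \emph{membership} $u_T=u_T(y)$ for every task. At the root, $u_T\equiv1$. If $T'$ is created by the plan for $(T,i)$ from stage $j$, with filter $\sigma$ and test $\psi$, then $u_{T'}:=F_{T'}(u_T,y_T)$, where
\begin{equation}\label{eq:member}
F_{T'}(u,y):=\capp_{\kappa'}\Bigl(g_{T,i,j}(u,y)\cdot\ramp_{m',2m'}(|y^\sigma|)\cdot\psi\cdot u\Bigr).
\end{equation}
Note that a solution for $\T_k$ already determines the gates $g_{T,i,k}$ and, once the plans of stage $k$ are chosen, all memberships in $\T_{k+1}$.

\begin{definition}
A solution $y$ for $\T_k$ is \emph{settled} if $g_{T,i,k}(u_T,y_T)\cdot\norm{u_T}<1$ for every $T\in\T_k$ and every scale $i$ of $T$.
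\end{definition}

\section{Rounding a Settled Solution}\label{sec:round}

In this section we prove the following.

\begin{proposition}\label{prop:round}
Given a task tree and a settled solution, one can compute a cut of cost $\ON(N^\eps)\cdot c^*$ in polynomial time.
\end{proposition}

Fix a task $T$. We write $y$ and $u$ for $y_T$ and $u_T$, and let $U:=\{A\mid u(A)=1\}$. A path is \emph{steep in $T$} if all its nodes are in $U$ and $p$ is larger at its first node than at its last node by at least $\theta$. A set of bundles \emph{blocks} $T$ if every steep path uses an arc of one of them. A bundle \emph{touches} $U$ if one of its arcs has an endpoint in $U$. We charge our costs to
\[
X_T:=\frac1\theta\sum_{v\text{ touches }U}c(v)\,x(v).
\]
A node $A\in U$ is \emph{central} if $\err(A)\ge\theta/4$. The task is \emph{spread} if $u(\Ball(A,\theta/M))\le t$ for every central node $A$. Every task with $\kappa=t$ is spread, so only leaf children can fail to be spread. Let
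\[
G_0:=M^2/\varphi_2,\qquad G_2:=3G_0,\qquad G_1:=200\,C_0G_2,\qquad G_3:=3C_0\Lambda_3G_1=C_1G_2 .
\]
We call a task of kind $e$ \emph{cheap} if it has a blocking set of cost at most $G_e\,t^\eps X_T$. We show by induction from the leaves of the task tree that every spread task is cheap.

If $U=\emptyset$, then there is nothing to do, so assume $U\ne\emptyset$. This has three consequences.
\begin{compactenum}[(a)]
\item We have $|y|\le m$. For a task other than the root, this holds because at a node of $U$ all factors in~\eqref{eq:member} equal $1$.
\item If $T$ has kind 1 or 3, then all $A\in U$ satisfy $p(A)\le\Lambda\theta$ if the sign is $+$, and $\bar p(A)\le\Lambda\theta$ if the sign is $-$. For kind 3 this follows from~(a). For kind 1 it follows from~\eqref{eq:dist} and the test that created $T$.
\item For each scale there is a plan with defect less than $1$ and gate $1$ at $(u,y)$. Indeed, the solution is settled and $\norm u\ge1$, so some plan has defect less than $1$. The earliest such plan has gate $1$. Below we use only these plans.
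\end{compactenum}

Let $i^*:=\max\{0,\lfloor\log_Lt\rfloor\}$. We first delete the set $S_0$ of bundles that touch $U$ and have $x(v)>\rho_{i^*}$. This costs at most
\[
M^{i^*+2}X_T\le M^2\max\{1,t\}^\eps X_T\le G_0\,t^\eps X_T .
\]
On a steep path that avoids $S_0$, each arc lowers $p$, and also each $p^\sigma$, by at most $\rho_{i^*}\le\theta/100$.

\begin{lemma}\label{lem:balls}
Let $T$ be a spread task of kind 1 or 3 whose children are cheap. Then $T$ is cheap.
\end{lemma}
\begin{proof}
Negating all node variables and reversing all arcs exchanges $p$ with $\bar p$ and the filter $\alpha$ with $\neg\alpha$. It preserves distances and, up to reversal, steep paths. So we may assume that the sign is $+$.

\emph{Choice of children.} The \emph{scale of} a central node $A$ is the least $i\ge0$ with $u(\Ball(A,\rho_i))>t_{i+1}$. It exists since $u(A)=1$. By minimality, or for $i=0$ because $T$ is spread, we have
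\begin{equation}\label{eq:growth}
u(\Ball(A,\rho_i))>t_i/L\qquad\text{and}\qquad 1\le u(\Ball(A,M\rho_i))\le t_i .
\end{equation}
In particular, $i$ is a scale of $T$ and $i\le i^*$.

Fix $i$ and write $\rho=\rho_i$. Let $\mathcal N_i$ be a maximal set of central nodes of scale $i$ with pairwise distances greater than $2\rho$. For each $C\in\mathcal N_i$, some node of $\Ball(C,\rho)$ is within distance $10\rho$ of a pivot of the plan. Otherwise we would have $\Pi>t_{i+1}^2$, and the defect would exceed $1$. So there is a pivot $\alpha$ with $d(C,\alpha)\le11\rho$. Let $T_C$ be the child it creates.

By~\eqref{eq:dist} and~(b) we have $|y^\alpha|\le p(C)+11\rho\le m'$. The test $\psi$ of $T_C$ vanishes outside $\Ball(C,55\rho)$, so $\norm{\psi u}\le t_i=\kappa'$ by~\eqref{eq:growth}. Hence the membership of $T_C$ is exactly $\psi u$. Let $S$ be the union of $S_0$ and cheapest blocking sets for all $T_C$, over all scales.

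\emph{The set $S$ blocks $T$.} Let $P$ be a steep path that avoids $S_0$, and let $p_0$ be the value of $p$ at its last node. Let $A$ be the last node of $P$ with $p(A)\ge p_0+\theta/2$. Then $p(A)\le p_0+3\theta/4$. Since $|y|\ge p_0+\theta$, the node $A$ is central. Let $i$ be its scale, let $C\in\mathcal N_i$ be within distance $2\rho$ of $A$, and let $\alpha$ be the pivot of $T_C$. Then $d(A,\alpha)\le13\rho$.

We follow $\bar p^{\,\alpha}$ along $P$, starting from $A$. At $A$ it is at most $13\rho$. At the last node it is at least
\[
|y^\alpha|-p_0\ge p(A)-13\rho-p_0\ge\theta/2-13\rho\ge14\rho .
\]
Each arc raises it by at most $\rho$. Let $P'$ be the subpath from $A$ to the first later node with $\bar p^{\,\alpha}\ge14\rho$. Every node $B$ of $P'$ has $\bar p^{\,\alpha}(B)\le15\rho$ and $p(B)\le p(A)\le|y^\alpha|+13\rho$. By~\eqref{eq:dist} we get $d(B,\alpha)\le43\rho$, so $\psi(B)=1$. Along $P'$ the value $p^\alpha$ drops by at least $\rho$. Thus $P'$ is steep in $T_C$ and uses a bundle of $S$.

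\emph{Cost.} Fix a bundle $v$ and a scale $i$. The endpoints of $v$ in $U$ lie on four hard paths. On each of them, distances are differences of $p$-values, and these values lie in $[0,\Lambda\theta]$. So the endpoints can be divided into at most $4(\Lambda\theta/\rho+1)\le8\Lambda M^{i+2}$ classes of diameter at most $\rho$.

The nodes $C\in\mathcal N_i$ for which $\Ball(C,55\rho)$ meets a fixed class are within distance $111\rho$ of each other. Their balls of radius $\rho$ are disjoint and lie in the ball of radius $M\rho$ around any one of them. By~\eqref{eq:growth} there are at most $L$ such nodes. Hence $v$ contributes to $X_{T_C}$ for at most $8L\Lambda M^{i+2}$ nodes $C\in\mathcal N_i$. As $x^\alpha\le x$ and $\theta/\rho=M^{i+2}$, we get
\[
\sum_{C\in\mathcal N_i}t_i^\eps X_{T_C}\le t^\eps L^{-\eps i}\cdot8L\Lambda M^{2i+4}X_T\le2^{-i}C_0\Lambda\,t^\eps X_T .
\]
For kind 3 all children have kind 1, and $c(S)\le(G_0+2C_0\Lambda_3G_1)\,t^\eps X_T\le G_3\,t^\eps X_T$. For kind 1 the children have kind 2 if $i<i_1$, and
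\[
c(S)\le\bigl(G_0+44C_0(2G_2+2^{1-i_1}G_1)\bigr)t^\eps X_T\le\bigl(G_0+88C_0G_2+G_1/2\bigr)t^\eps X_T\le G_1\,t^\eps X_T.\qedhere
\]
\end{proof}

For kind 2 we cannot afford to recurse into all leaves of the decision tree. We sample a few of them, and leave the nodes on which the sample is misleading to a repair child.

\begin{lemma}\label{lem:split}
Let $T$ be a task of kind 2 whose spread children are cheap. Then $T$ is cheap.
\end{lemma}
\begin{proof}
For each leaf $\sigma$, let $\ell_\sigma$ be the least $\ell\in\{1,\frac12,\dots,2^{-r}\}$ with $|y^\sigma|\le\ell m$, and let $T_\sigma$ be the corresponding leaf child. Its membership is exactly $u$. Since $\ell_\sigma\le2^{-r}+2|y^\sigma|/m$, we have $\sum_\sigma\ell_\sigma\le3$.

\emph{Most leaf children are spread.} Suppose that $T_\sigma$ is not spread, and let $\theta'=\ell_\sigma\theta/40$. Then some ball of radius $\theta'/M$ around a central node of $T_\sigma$ has $u$-weight more than $\varphi_2t$. Any two nodes $A,B$ of this ball satisfy $\err^\sigma(A)-8d^\sigma(A,B)\ge\theta'/4-17\theta'/M>\theta'/10$. Hence $\Phi_\sigma\ge\varphi_2^2t^2\ell_\sigma\theta/400$. On the other hand, the defect is less than $1$ and $|y|\le m$, so $\Phi<2\xi t^2m=\varphi_2^2t^2\theta/(2000K)$. Therefore the numbers $\ell_\sigma$ of all such leaves sum to less than $1/(5K)$.

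\emph{Sampling.} Select each leaf independently with probability $\min\{1,K\ell_\sigma\}$. Let $w_\sigma$ be the inverse of this probability if $\sigma$ is selected, and $0$ otherwise. Let $T_w$ be the repair child for $w$, with test $\psi$. For each node $A$, the estimate $\tilde p(A):=\sum_\sigma w_\sigma p^\sigma(A)$ has mean $p(A)$ and variance at most $\sum_\sigma(\ell_\sigma m)^2/(K\ell_\sigma)\le3m^2/K$. By Chebyshev's inequality, $\psi(A)>0$ has probability at most $1200\Lambda_2^2/K\le\varphi_1/5$. Since $\sum_\sigma x^\sigma=x$, the expected sum of $X_{T_\sigma}$ over the selected leaves is at most $40KX_T$. By Markov's inequality, each of the following fails with probability at most $1/5$:
\[
\text{all selected $T_\sigma$ are spread},\quad\ \norm{\psi u}\le\varphi_1t,\quad\ \sum_\sigma w_\sigma\ell_\sigma\le15,\quad\ \sum_{\sigma\text{ selected}}X_{T_\sigma}\le200KX_T .
\]
Fix a selection for which all four hold. Then the membership of $T_w$ is exactly $\psi u$, and $X_{T_w}\le5X_T$. Let $S$ be the union of $S_0$ and cheapest blocking sets for $T_w$ and all selected $T_\sigma$. Then
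\[
c(S)\le\bigl(G_0+5G_3\varphi_1^\eps+200KG_3\varphi_2^\eps\bigr)t^\eps X_T\le G_2\,t^\eps X_T .
\]

\emph{The set $S$ blocks $T$.} Let $P$ be a steep path that avoids $S_0$, and let $p_0$ be the value of $p$ at its last node. Let $P_1$ be the prefix that ends at the first node with $p\le p_0+0.8\theta$, and let $P_2$ be the suffix that starts at the last node with $p\ge p_0+0.2\theta$. Then $p\ge p_0+0.79\theta$ on $P_1$ and $p\le p_0+0.21\theta$ on $P_2$. Along each of them $p$ drops by at least $\theta/5$. If $\psi\equiv1$ on $P_1$ or on $P_2$, then this subpath is steep in $T_w$ and we are done. Otherwise there are nodes $A$ on $P_1$ and $B$ on $P_2$ at which $|\tilde p-p|<\theta/10$. Then
\[
\sum_\sigma w_\sigma\bigl(p^\sigma(A)-p^\sigma(B)\bigr)>0.38\,\theta>\frac\theta{40}\sum_\sigma w_\sigma\ell_\sigma .
\]
So for some selected leaf $\sigma$, the subpath from $A$ to $B$ is steep in $T_\sigma$.
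\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:round}]
By Lemmata~\ref{lem:balls} and~\ref{lem:split}, every spread task is cheap. The root is spread, has $X_T\le c^*$, and every $(s,z)$-path is steep in it. This gives a cut of cost at most $G_3N^\eps c^*$. The proofs use of the children's blocking sets only that they meet the cost bound, so we can compute such sets bottom-up. In Lemma~\ref{lem:split} we try all of the constantly many selections.
\end{proof}

\section{Computing a Settled Solution}\label{sec:search}

Adding tasks adds constraints, which may force the solution to move, which in turn may invalidate the plans. In this section we show that this process can be made to converge quickly.

\begin{proposition}\label{prop:search}
In polynomial time one can either compute a task tree with a settled solution, or conclude that no cut has cost at most $c^*$.
\end{proposition}

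\paragraph{Size and stability of task trees.}
Let $h(T):=i+1$ if $T$ was created by a plan of scale $i$, and let $h(T):=1$ for the root. All plans below come from Lemma~\ref{lem:plan}.

\begin{lemma}\label{lem:size}
There is a constant $Z\ge2$ such that the following holds.
\begin{compactenum}[(i)]
\item A plan of scale $i$ has at most $Z^{i+1}$ pivots and at most $Z^{i+1}$ children. If it was made for the function $a$, then its pivots satisfy $\alpha\le Z^{i+1}a/\kappa$.
\item For a task $T$, a scale $i$, and a child created at this scale, the ratios $m/\rho_i$, $m/\theta'$, $m/m'$, and $\kappa/t_{i+1}$ are at most $Z^{h(T)+i+1}$.
\item Along each path from the root, the values $h(T)$ sum to $\ON(\log N)$. All tasks have $m\ge\theta\ge N^{-\ON(1)}$, and $|\T_k|\le2^kN^{\ON(1)}$.
\end{compactenum}
\end{lemma}
\begin{proof}
Parts (i) and (ii) follow from the definitions and Lemma~\ref{lem:plan}, since $m/\theta=\ON(M^{h(T)})$, $\theta/\theta'=\ON(M^i)$, $m'\ge\theta'$, and $\kappa/t\le1/\varphi_2$.

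For (iii), the size starts at $N$, stays at least $\varphi_2$, and is divided by at least $L^i$ in a step of scale $i$. Steps from kind 1 to kind 1 and from kind 2 to kind 3 at least halve it. The only other steps lead from kind 3 to kind 1 and from kind 1 to kind 2, and at most two of these are consecutive. This bounds the sum of the values $h(T)$, and (ii) then bounds $\theta$. A task of $\T_k$ is determined by the births and the values $h$ along its path from the root, together with one of at most $Z^h$ choices per step. This gives $2^kN^{\ON(1)}$ possibilities.
\end{proof}

Next we show that memberships react only to average changes of the solution. This is the reason for conditioning on pivots rather than on single nodes. Fix a task $T$ and local measures $y,y'$. For a tuple $\mathbf A$ of at most $q$ nodes, let $\delta(\mathbf A)$ be the maximum of $|y(\gamma)-y'(\gamma)|/m$ over the terms $\gamma$ whose variables all occur in $\mathbf A$. For non-negative functions $a,n$ on the nodes, let
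\[
\delta(a,n;y,y'):=\sum_{\mathbf A=(A_1,\dots,A_q)}a(A_1)\prod_{l=2}^q\frac{n(A_l)}\kappa\cdot\delta(\mathbf A).
\]

\begin{lemma}\label{lem:lip}
There is a constant $Z_1\ge2$ such that the following holds. Let $F$ be the map $(u,y)\mapsto g_{T,i,j}(u,y)\cdot u$, or the map $F_{T'}$ of a child of $T$ created at scale $i$. Let $u,u',a$ be admissible, and let $n\ge a$ with $\norm n\ge\kappa$. Let $\lambda\ge1$ be such that every pivot occurring in the definition of $F$ satisfies $\alpha\le\lambda Z^{i+1}n/\kappa$. Then
\[
\norm{F(u,y)-F(u',y')}\le\lambda^qZ_1^{h(T)+i+1}\Bigl(\norm{u-a}+\norm{u'-a}+\min\bigl\{\norm a,\ \delta(a,n;y,y')\bigr\}\Bigr).
\]
\end{lemma}
\begin{proof}
Call a factor \emph{moderate} if it is at most $Z^{\ON(h(T)+i+1)}$. We pass from $(u,y)$ via $(a,y)$ and $(a,y')$ to $(u',y')$. Since $\capp$ is $2$-Lipschitz, we may ignore it.

In the first and the last step, only the first argument changes. The quantities $\Pi$ and $\Phi/\max\{m,|y|\}$ are quadratic forms in $u$ with coefficients in $[0,1]$. So they change by at most $2\kappa\norm{u-a}$. By Lemma~\ref{lem:size}(ii), the gate changes by a moderate multiple of $\norm{u-a}/\kappa$, and $F$ changes by a moderate multiple of $\norm{u-a}$. The same holds for $u'$.

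In the middle step, both values of $F$ lie between $0$ and $a$ pointwise, which gives the bound $\norm a$. For the other bound, write $\partial f$ for the absolute change of a quantity $f$, and let $\delta^*:=(\lambda Z^{i+1})^r\delta(a,n;y,y')$. Each of $|y^\sigma|$, $p^\sigma(A)$, $\bar p^{\,\sigma}(A)$, $d(A,\alpha)$, and $d^\sigma(A,B)$ is a sum of at most two averages of values $y(\gamma)$, taken over independent draws from at most $r$ pivots. We bound each pivot by $\lambda Z^{i+1}n/\kappa$ and $a(B)$ by $n(B)$. We then pad the tuples to length $q$. This can only increase the bound, because $\delta(\mathbf A)$ grows with $\mathbf A$ and $\norm n\ge\kappa$. We obtain
\[
\norm a\cdot\partial|y^\sigma|\le m\delta^*,\qquad
\sum_Aa(A)\,\partial f(A)\le2m\delta^*,\qquad
\sum_{A,B}a(A)a(B)\,\partial d^\sigma(A,B)\le2m\kappa\delta^*
\]
for $f\in\{p^\sigma,\bar p^{\,\sigma},d(\cdot,\alpha)\}$. By Lemma~\ref{lem:size}, every ramp has slope at most a moderate multiple of $1/m$, and the numbers of pivots and leaves and the weights $w_\sigma$ are moderate. Hence $\sum_Aa(A)\,\partial\psi(A)$ and $\norm a\cdot\partial\ramp_{m',2m'}(|y^\sigma|)$ are at most moderate multiples of $\delta^*$. Likewise, $\partial\Pi$ and
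\[
\partial\frac{\Phi}{\max\{m,|y|\}}\le\frac{\partial\Phi}m+\norm a^2\,\frac{\partial|y|}m
\]
are at most moderate multiples of $\kappa\delta^*$. So $\norm a$ times the change of the gate is at most a moderate multiple of $\delta^*$. All factors multiplying $a$ lie in $[0,1]$, so adding these bounds proves the lemma.
\end{proof}

\paragraph{The objective.}
Let $\nu:=2^{-2q-2}$. We give the root the \emph{importance} $\omega:=1$. For a child $T'$ of $T$ we put
\[
\omega_{T'}:=\omega_T\,Y^{-h(T)-h(T')}\,2^{-(q+1)(b(T')-b(T))},\qquad
\mathrm{Lip}_{T'}:=2\cdot2^{q(b(T')-b(T))}Z_1^{h(T)+h(T')} .
\]
A task has at most $Z^h$ children with a given birth and a given value $h$. So we can fix the constant $Y$ so large that
\begin{equation}\label{eq:contract}
\sum_{T'\text{ child of }T}\omega_{T'}\,\mathrm{Lip}_{T'}\,Z^{2(h(T)+h(T'))}\le\frac\nu5\,\omega_T .
\end{equation}
By Lemma~\ref{lem:size}(iii), every $T\in\T_k$ has $\omega_T\ge2^{-(q+1)k}N^{-\ON(1)}$.

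The algorithm maintains task trees $\T_0\subseteq\T_1\subseteq\dots$ with solutions $y_0,y_1,\dots$, and writes $y_{k,T}$ for the local measure of $T$ in $y_k$. For $T\in\T_k$ let $a_T^k:=u_T(y_{k-1})$, where $a_T^0\equiv1$ for the root. Define
\[
n_T^k:=a_T^k+\max_{b(T)\le j\le k}2^{b(T)-j}a_T^j+\frac{\kappa_T}N,\qquad
\mu_T^k(A_1,\dots,A_q):=a_T^k(A_1)\prod_{l=2}^q\frac{n_T^k(A_l)}{\kappa_T},
\]
where the maximum is pointwise. For $k<b(T)$ let $a_T^k:=0$ and $\mu_T^k:=0$. We have $\kappa_T\le\norm{n_T^k}\le4\kappa_T$, and $\norm{n_T^k-n_T^{k-1}}\le2\norm{a_T^k-a_T^{k-1}}$ for $k>b(T)$. Changing one factor at a time gives
\begin{equation}\label{eq:mu}
\norm{\mu_T^k-\mu_T^{k-1}}\le q4^q\norm{a_T^k-a_T^{k-1}} .
\end{equation}

By Lemma~\ref{lem:lip}, the weights $\mu_T^k$ say which values of the solution must be kept stable. In stage $k$ we add to the objective only the increase of these weights. Let $W_k(T,\mathbf A)$ be $\omega_T(\mu_T^k(\mathbf A)-\mu_T^{k-1}(\mathbf A))^+$, rounded up to a multiple of a number $\zeta$ fixed below. Then
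\begin{equation}\label{eq:dominate}
\sum_{j\le k}W_j(T,\mathbf A)\ge\omega_T\,\mu_T^k(\mathbf A).
\end{equation}
With $N_k:=5q16^qN\nu^k$ and $\Gamma:=(\nu/(500\,q16^q))^2$, define the convex quadratic forms
\[
Q_k(y):=\sum_{T\in\T_k}\sum_{\mathbf A}W_k(T,\mathbf A)\sum_\gamma\Bigl(\frac{y_T(\gamma)}{m_T}\Bigr)^2,\qquad
\Psi_k:=\sum_{j=0}^k\Gamma^j\,\frac{Q_j}{N_j}.
\]
Here $\gamma$ ranges over the at most $4^q$ terms whose variables occur in $\mathbf A$, including the empty term.

\paragraph{The algorithm.}
Algorithm~\ref{alg} runs up to a stage $k_0=\ON(\log N)$ fixed below. It keeps a global polytope $\PP$, which initially consists of the solutions for $\T_0$. When the algorithm backtracks, it discards plans and objective terms, but it never removes variables or constraints from $\PP$. If $\PP$ becomes empty, then it stops and reports that no cut has cost at most $c^*$. This is correct, since such a cut gives a solution for all tasks ever created.

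\begin{algorithm}[t]
\SetKwProg{Fn}{function}{}{}
\Fn{\textup{\texttt{search}($k$)}}{
\While{true}{
$y_k\leftarrow$ a minimizer of $\Psi_k$ over $\PP$\;
\lIf{$k>0$ \textup{and} $\Psi_k(y_k)>\Psi_{k-1}(y_{k-1})+3\Gamma^k$}{\Return}
\lIf{$k=k_0+1$}{output $\T_{k_0}$ and $y_{k_0}$, and stop}
for each $T\in\T_k$ and each scale, make a plan for $(a_T^k,y_{k,T})$ by Lemma~\ref{lem:plan}\;
form $\T_{k+1}$ and add the variables and constraints of its new tasks to $\PP$\;
compute $a^{k+1}$ and $\Psi_{k+1}$, and call \texttt{search}($k+1$)\;
}}
\caption{The algorithm behind Proposition~\ref{prop:search}. It starts with \texttt{search}(0).}\label{alg}
\end{algorithm}

We say that $y_k$ is \emph{accepted} if the call does not return upon computing it. Since $\PP$ is convex and only gains constraints, first-order optimality shows that every later point $y\in\PP$ satisfies
\begin{equation}\label{eq:pyth}
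\Psi_k(y)\ge\Psi_k(y_k)+\Psi_k(y-y_k).
\end{equation}
As $\Psi_{k-1}\le\Psi_k$, an accepted $y_k$ therefore satisfies
\begin{equation}\label{eq:move}
Q_j(y_k-y_{k-1})\le3\,\Gamma^{k-j}N_j\qquad\text{for all }j<k .
\end{equation}
Call a solution $y$ for $\T_k$ \emph{$k$-close} if $Q_j(y-y_{k-1})\le9\,\Gamma^{k-j}N_j$ for all $j<k$. If $y_k$ is accepted, then it is $k$-close. Moreover, every $(k+1)$-close solution is then $k$-close, because $\sqrt{Q_j}$ is a seminorm and $3\sqrt\Gamma+\sqrt3\le3$.

The next lemma says that the amount of new membership decays geometrically. To account for tasks whose mass has outgrown their mass bound, we let
\[
H_T(y):=\Bigl(1+\frac{|y_T|}{m_T}\Bigr)^2,\qquad
\Delta_k(y):=\sum_{T\in\T_k}\omega_TH_T(y)\,\norm{a_T^k-a_T^{k-1}} .
\]
All masses are at most $1$, so $H_T(y)\le N^{\ON(1)}$. Hence we can fix $\zeta=N^{-\ON(1)}$ such that, for all $k\le k_0+1$, rounding adds at most $N\nu^k$ to $\sum_{T,\mathbf A}H_T(y)W_k(T,\mathbf A)$.

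\begin{lemma}\label{lem:decay}
At any time, the following holds for the current trees and solutions.
\begin{compactenum}[(i)]
\item If $y$ is $k$-close, then $\Delta_k(y)\le4N\nu^k$, $Q_k(y)\le N_k$, and $\norm{W_k}\le N_k$.
\item If a $(k+1)$-close solution exists, then $g_{T,i,k}(a_T^{k+1},y_{k,T})\cdot\norm{a_T^{k+1}}\le2^{-k}N^{\ON(1)}$ for all $T\in\T_k$ and all scales $i$ of $T$. The exponent does not depend on $k$ or $k_0$.
\end{compactenum}
\end{lemma}
\begin{proof}
The first bound in (i) implies the other two. Indeed, by~\eqref{eq:mu}, both $Q_k(y)$ and $\norm{W_k}$ are at most
\[
4^q\sum_{T,\mathbf A}H_T(y)W_k(T,\mathbf A)\le4^q\bigl(q4^q\Delta_k(y)+N\nu^k\bigr)\le N_k .
\]
We prove the first bound by induction. For $k=0$ we have $\Delta_0(y)=4N$. Now let $y$ be $(k+1)$-close. Then $y_0,\dots,y_k$ are accepted, so by induction $\Delta_k(y)\le4N\nu^k$ and $\norm{W_j}\le N_j$ for $j\le k$. For $T\in\T_{k-1}$ let
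\[
\delta_T:=\delta(a_T^{k-1},n_T^{k-1};y_{k,T},y_{k-1,T}),\qquad\mv_T:=\min\{\norm{a_T^{k-1}},\delta_T\}.
\]
For tasks with birth $k$ let $\mv_T:=0$. For $T\in\T_k$ put
\[
R_T:=\norm{a_T^{k+1}-a_T^k}+\norm{a_T^k-a_T^{k-1}}+\mv_T .
\]

\emph{Step 1: changes at a child are caused by changes at its parent.}
We apply Lemma~\ref{lem:lip} with $a=a_T^{k-1}$ and $n=n_T^{k-1}$. For pivots from stages up to $j\le k-1$ we may take $\lambda=2^{j-b(T)}$, by Lemma~\ref{lem:size}(i) and the definition of $n_T^{k-1}$. First, for all $T\in\T_k$ and all scales $i$,
\begin{equation}\label{eq:gate}
g_{T,i,k}(a_T^{k+1},y_{k,T})\cdot\norm{a_T^{k+1}}\le2^{q(k-b(T))}Z_1^{h(T)+i+1}R_T .
\end{equation}
If $b(T)=k$, then this holds because $a_T^{k-1}=0$ and so $\norm{a_T^{k+1}}\le R_T$. Otherwise it follows from Lemma~\ref{lem:lip}, because the plan from stage $k-1$ has defect $0$ at $(a_T^{k-1},y_{k-1,T})$. Second, every child $T'\in\T_{k+1}$ of $T$ satisfies
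\begin{equation}\label{eq:child}
\norm{a_{T'}^{k+1}-a_{T'}^k}\le\mathrm{Lip}_{T'}\,R_T .
\end{equation}
If $b(T')=k+1$, then $a_{T'}^k=0$, and this follows from~\eqref{eq:member} and~\eqref{eq:gate}. Otherwise, apply Lemma~\ref{lem:lip} to $a_{T'}^{k+1}=F_{T'}(a_T^{k+1},y_{k,T})$ and $a_{T'}^k=F_{T'}(a_T^k,y_{k-1,T})$.

We have $|y_{T'}|\le|y_T|$, so $H_{T'}(y)\le Z^{2(h(T)+h(T'))}H_T(y)$ by Lemma~\ref{lem:size}(ii). The membership of the root never changes. Thus~\eqref{eq:contract} and~\eqref{eq:child} give
\begin{equation}\label{eq:step1}
\Delta_{k+1}(y)\le\frac\nu5\,R,\qquad\text{where }R:=\sum_{T\in\T_k}\omega_TH_T(y)R_T .
\end{equation}

\emph{Step 2: the solution moves little.}
Let $T\in\T_{k-1}$ and $f_T:=\bigl||y_T|-|y_{k-1,T}|\bigr|/m_T$. If $a_T^k=0$, then $\mv_T\le\norm{a_T^k-a_T^{k-1}}$. Otherwise $|y_{k-1,T}|\le2m_T$ by~\eqref{eq:member}, and $H_T(y)\le(3+f_T)^2\le18+2f_T^2$. Therefore
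\[
\sum_T\omega_TH_T(y)\mv_T\le\Delta_k(y)+18\sum_T\omega_T\delta_T+2\sum_T\omega_T\norm{a_T^{k-1}}f_T^2 .
\]
By~\eqref{eq:dominate}, the Cauchy--Schwarz inequality, and~\eqref{eq:move},
\[
\sum_T\omega_T\delta_T\le\sum_{j<k}\sqrt{\norm{W_j}\,Q_j(y_k-y_{k-1})}\le\sqrt3\sum_{j<k}\Gamma^{(k-j)/2}N_j .
\]
Using $\norm{a_T^{k-1}}\le\norm{\mu_T^{k-1}}$, inequality~\eqref{eq:dominate}, the empty term in $Q_j$, and the $k$-closeness of $y$,
\[
\sum_T\omega_T\norm{a_T^{k-1}}f_T^2\le\sum_{j<k}Q_j(y-y_{k-1})\le9\sum_{j<k}\Gamma^{k-j}N_j .
\]
Since $N_j=N_k\nu^{j-k}$, these two sums, with their factors $18$ and $2$, contribute at most
\[
50N_k\sum_{l\ge1}(\sqrt\Gamma/\nu)^l\le100N_k\sqrt\Gamma/\nu=N\nu^k .
\]

\emph{Step 3: conclusion.}
By Step 2, $R\le\Delta_{k+1}(y)+2\Delta_k(y)+N\nu^k\le\Delta_{k+1}(y)+9N\nu^k$. Together with~\eqref{eq:step1} this gives $R\le12N\nu^k$ and $\Delta_{k+1}(y)\le4N\nu^{k+1}$, which proves (i). It also gives $R_T\le R/\omega_T\le2^{(q+1)k}\nu^kN^{\ON(1)}$ for every $T\in\T_k$. Since $h(T)+i=\ON(\log N)$ and $\nu=2^{-2q-2}$, part (ii) follows from~\eqref{eq:gate}.
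\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:search}]
Fix $k_0=\ON(\log N)$ such that the bound in Lemma~\ref{lem:decay}(ii) is less than $1$ for $k=k_0$, and run Algorithm~\ref{alg}.

\emph{Correctness.} When the algorithm produces an output, $y_{k_0+1}$ is accepted and hence $(k_0+1)$-close. Since $a_T^{k_0+1}=u_T(y_{k_0})$, Lemma~\ref{lem:decay}(ii) says that $y_{k_0}$ is settled.

\emph{Number of iterations.} We claim that within one call of \texttt{search}($k$), the minimum of $\Psi_k$ rises by more than $\Gamma^{k+1}$ from each iteration to the next. Suppose that \texttt{search}($k+1$) has just returned, and let $y$ minimize $\Psi_k$ over the current polytope. If $\Psi_k(y)\le\Psi_k(y_k)+\Gamma^{k+1}$, then $y$ is $(k+1)$-close by~\eqref{eq:pyth}. Lemma~\ref{lem:decay}(i) then gives
\[
\Psi_{k+1}(y)=\Psi_k(y)+\Gamma^{k+1}\frac{Q_{k+1}(y)}{N_{k+1}}\le\Psi_k(y_k)+2\Gamma^{k+1}.
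\]
So \texttt{search}($k+1$) would not have returned, which proves the claim.

For $k>0$, the accepted values of $\Psi_k$ lie between $\Psi_{k-1}(y_{k-1})$ and $\Psi_{k-1}(y_{k-1})+3\Gamma^k$. For $k=0$ they lie in $[0,1]$ by Lemma~\ref{lem:decay}(i). Hence each call makes at most $3/\Gamma+2$ iterations. This is a constant, and the recursion has depth $\ON(\log N)$, so there are $N^{\ON(1)}$ iterations in total. Since \texttt{search}(0) never returns, the algorithm ends with an output or with an empty polytope.

\emph{Running time.} By Lemma~\ref{lem:size}(iii), each iteration adds $N^{\ON(1)}$ variables and constraints to $\PP$. The pivots, the task parameters, and the weights $W_k$ have $\ON(\log N)$ bits per entry, regardless of the solutions from which they were derived. So each $y_k$ is the optimum of a convex quadratic program of polynomial size with linear constraints. Such programs can be solved exactly in polynomial time~\cite{KTK}. Finally, one application of~\eqref{eq:member} multiplies the length of a common denominator by a constant and adds a polynomial. Task trees have depth $\ON(\log N)$, so the memberships can be computed exactly in polynomial time as well.
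\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cc}]
Apply Proposition~\ref{prop:search} with $c^*=0,1,2,4,\dots$ until it returns a settled solution. This happens after polynomially many trials, with $c^*$ at most twice the optimum. Then apply Proposition~\ref{prop:round}.
\end{proof}

\section{Conclusion}\label{sec:concl}

We showed that minimum temporal separators can be approximated in polynomial time within any fixed power of the input size, with no restriction on the temporal graph. The only temporal feature we used is that one may wait at a vertex, which orders the copies of each vertex into chains. For this reason the method does not cover deadlines or bounded waiting times.

The exponent of the running time grows very quickly with $1/\eps$, so the algorithm is not practical. We also do not know whether the ratio is close to optimal. Is there a polylogarithmic approximation? Can one achieve the ratio $\ON(|V|^\eps)$ when the number of time-edges is superpolynomial in $|V|$? Finally, the search in Section~\ref{sec:search} uses little about cuts beyond Lemmata~\ref{lem:plan}, \ref{lem:size}, and~\ref{lem:lip}. It may give polynomial running times for other rounding algorithms that condition in logarithmically many adaptive rounds.

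\end{document}
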